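\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}

\title{gPAV-Based Schemes of Arbitrary Order for the Compressible Navier--Stokes Equations: Stability, Convergence to Weak Solutions and Error Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
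We construct schemes of arbitrary order in space and time that converge to finite-energy weak solutions of the isentropic compressible Navier--Stokes equations and need no nonlinear solver. A positive auxiliary variable, updated by an explicit formula as in the generalized Positive Auxiliary Variable (gPAV) method, sets the weight with which any conservative high-order step is combined with a linear upwind step. For every step size the density stays positive and a modified energy does not increase. On the torus of dimension $d=2,3$, for every adiabatic exponent $\gamma>d/2$ and all finite-energy data, vacuum included, a subsequence converges to a renormalized weak solution. In three dimensions this holds if the time step $\tau$ and the mesh size $h$ satisfy $\tau=o(h^{3/2})$. For each $k\ge2$ we give such a scheme with error $O(\tau^k+h^{2k})$ on smooth flows, under a parabolic step restriction.
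\end{abstract}

\noindent Keywords: {\em compressible Navier--Stokes equations; weak solution; high-order scheme; generalized positive auxiliary variable; effective viscous flux}

\section{Introduction}

The isentropic compressible Navier--Stokes equations are the basic model of a viscous gas. For large data, the theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} provides global weak solutions when $\gamma>d/2$. Smaller exponents in three dimensions have been reached very recently \cite{HPZ,LZ}. The density of a weak solution may jump, vanish or be unbounded. One would like a numerical method that converges for all such data and is highly accurate whenever the flow is smooth.

The main obstacle is the pressure. The energy bound gives only weak convergence of the density. Strong convergence comes from two exact structures, the renormalized continuity equation and the effective viscous flux identity, and a discretization disturbs both. A second obstacle is that explicit transport requires a CFL condition, while the velocity has no a priori pointwise bound.

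Existing methods fall into two groups. Those in the first group come with a convergence theory. Karper \cite{Karper} proved that a fully implicit upwind method converges to a weak solution in three dimensions if $\gamma>3$, and he traced this restriction to the numerical diffusion. A recent result for heat-conducting flow is \cite{FLSY}. The stationary problem is treated in \cite{GHLM} and, for $\gamma>3/2$, in \cite{PS}. For time-dependent flow with smaller $\gamma$, convergence is known to measure-valued solutions, and hence to a strong solution while one exists \cite{FL,FLMS}. All these methods are of first order. Already for the stationary compressible Stokes problem, Gallou\"et, Herbin and Latch\'e \cite[Section 7]{GHL} singled out higher order as a difficult question.

The second group consists of higher-order methods that preserve positivity, such as \cite{Zhang,GMPT}. They are not known to converge for general data. To our knowledge, no published scheme of order above one has been proved to converge to weak solutions of the time-dependent equations for $d\ge2$, for any $\gamma$. The same holds for schemes that avoid nonlinear solves.

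Our starting point comes from gradient flows. Qian, Yang, Wang and Dong \cite{QYWD}, building on \cite{SXY,YD}, multiply the explicit term of a Cahn--Hilliard scheme by a scalar factor. This factor comes from a positive, decreasing auxiliary variable whose update is decoupled from the field equation and solved in closed form. It becomes small when the explicit term is large, which yields a priori bounds, and it stays near one for resolved solutions, which retains the order. We apply this mechanism to an entire high-order step. Our auxiliary variable decreases at the rate at which that step violates the relations needed for compactness.

We obtain three results on periodic grids for $\gamma>d/2$.
\begin{enumerate}
\item[(i)] Any conservative discretization converges to weak solutions if four computable convex residuals are controlled (Theorem \ref{thm:crit}). No upwind structure is assumed.
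\item[(ii)] The auxiliary variable enforces this control for any proposed method, at the cost of at most one symmetric positive definite solve per step. The resulting scheme is unconditionally stable, and it converges for all finite-energy data under a mild relation between $\tau$ and $h$ (Theorems \ref{thm:stab} and \ref{thm:conv}).
\item[(iii)] For every $k\ge2$, one of these schemes has order $k$ in time and $2k$ in space (Theorem \ref{thm:err}).
\end{enumerate}

Several ingredients are borrowed. Combining low- and high-order steps goes back to flux-corrected transport \cite{BB}, and a posteriori acceptance tests appear in \cite{CDL}. Coquel and LeFloch \cite{CL} restricted antidiffusive fluxes to prove convergence for scalar conservation laws. The plan of the compactness proof is that of \cite{Lions,Feireisl}. We handle the numerical diffusion in it by a truncation argument in the spirit of \cite{BM,CDM}.

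Section \ref{sec:method} defines the schemes and establishes stability and convergence. Section \ref{sec:order} gives the examples of arbitrary order and their error estimate. Section \ref{sec:end} discusses the scope of the results, and Appendix A proves the convergence criterion.

\section{gPAV-Based Stable and Convergent Schemes}\label{sec:method}

\subsection{Navier--Stokes Equations and Residual Formulation}

Let $\Omega=(\mathbb R/\mathbb Z)^d$ with $d\in\{2,3\}$, and let $Q=(0,T)\times\Omega$. We study
\begin{equation}\label{NS}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+\eta\nabla\dv u,
\end{equation}
where $p(\rho)=\rho^\gamma$, $\gamma>d/2$, $\mu>0$ and $\eta\ge0$. Put $\nu=\mu+\eta$. Unmarked single and double integrals are over $\Omega$ and $Q$. The energy is
\[
E[\rho,m]=\int\Big(\frac{|m|^2}{2\rho}+H(\rho)\Big),\qquad H(\rho)=\frac{\rho^\gamma}{\gamma-1}.
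\]
At $\rho=0$ the quotient is $0$ if $m=0$ and $+\infty$ otherwise. The initial density and momentum satisfy $\rho_0\ge0$, $\int\rho_0>0$ and $E[\rho_0,m_0]<\infty$. For a function $b$ of one variable we write
\[
b^\sharp(\lambda)=\lambda b'(\lambda)-b(\lambda),\qquad b(\lambda|\rho)=b(\lambda)-b(\rho)-b'(\rho)(\lambda-\rho).
\]
In particular $H^\sharp=p$. We denote the norm of $L^l(\Omega)$ by $\|\cdot\|_l$ and abbreviate $L^k(0,T;L^l(\Omega))$ to $L^kL^l$.

A \emph{weak solution} is a pair $0\le\rho\in L^\infty L^\gamma$, $u\in L^2(0,T;H^1)$ with three properties. It satisfies \eqref{NS} in distributions on $[0,T)\times\Omega$ with data $(\rho_0,m_0)$. In the same sense it satisfies
\begin{equation}\label{ren}
\partial_t\beta(\rho)+\dv(\beta(\rho)u)+\beta^\sharp(\rho)\dv u=0
\end{equation}
for every $\beta\in C^1[0,\infty)$ that is constant for large arguments. Finally, for almost every $t$,
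\begin{equation}\label{en}
E[\rho,\rho u](t)+\int_0^t\big(\mu\|\nabla u\|_2^2+\eta\|\dv u\|_2^2\big)\le E[\rho_0,m_0].
\end{equation}

We fix the exponents $a=2\gamma/(\gamma+1)$ and $a'=2\gamma/(\gamma-1)$. Let $s=6$ if $d=3$, and let $s$ be any finite number above $a'$ if $d=2$. Since $\gamma>d/2$, we have $2<a'<s$. Hence $1/r=1/a+1/s$ defines a number $r\in(1,2)$. We also fix $q\in(1,r)$.

Divide $\Omega$ into cubes of side $h\le1/2$. A grid function is a function that is constant on each cube. Set
\[
S_jf=f(\cdot+he_j),\qquad D_j^+=(S_j-1)/h,\qquad D_j^-=S_j^{-1}D_j^+ .
\]
Let $\nabla_h=(D_j^+)_j$, $\dv_hF=\sum_jD_j^-F_j$ and $\Delta_h=\dv_h\nabla_h$. On matrices $\dv_h$ acts by rows. The operator $\Delta_h^{-1}$ acts on the mean-free part of its argument and returns a mean-free function. We write $\D(u)=\mu\|\nabla_hu\|_2^2+\eta\|\dv_hu\|_2^2$ and $z^\pm=\max(\pm z,0)$.

Let $(\rho,m)$ be grid functions with $\rho>0$. A \emph{step} from this state is a quadruple $\sigma=(u,F,G,P)$ of grid functions: a velocity, a mass flux, a convective flux and a pressure. Its result is
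\begin{equation}\label{step}
\wt\rho=\rho-\tau\dv_hF,\qquad
\wt m=m-\tau\big(\dv_hG+\nabla_hP-\mu\Delta_hu-\eta\nabla_h\dv_hu\big).
\end{equation}
The step is \emph{admissible} if $\wt\rho>0$. Every conservative update $(\wt\rho,\wt m)=(\rho,m)-\tau\dv_h(F,\Sigma)$ has the form \eqref{step}, with
\begin{equation}\label{embed}
u=m/\rho,\qquad P=p(\rho),\qquad G_{ij}=\Sigma_{ij}-\delta_{ij}S_i(P-\eta\dv_hu)+\mu D_j^+u_i .
\end{equation}

For an admissible step put $g_j=|F_j-\rho u_j|+|F_j-(S_j\rho)u_j|$, and define four residuals:
\begin{align*}
\A(\sigma)&=\sum_j\Big\|\frac{g_j}{1+\rho+S_j\rho}\Big\|_{a'}+\|m-\rho u\|_1^2+\|G-m\otimes u\|_q+\|P-p(\rho)\|_1,\\
\B_1(\sigma)&=\frac{E[\wt\rho,\wt m]-E[\rho,m]}{\tau}+\D(u),\\
\B_2(\sigma)&=\int\Big(\frac{\wt\rho\log\wt\rho-\rho\log\rho}{\tau}+\rho\dv_hu\Big),\\
\W(\sigma)&=\frac1\tau\int H(\wt\rho|\rho)+\sum_j\int g_j\,|D_j^+H'(\rho)|.
\end{align*}
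They measure the error in the fluxes, the defects in the balances of energy and of $\rho\log\rho$, and a weak variation of the density. For a fixed state, \eqref{step} is affine in $\sigma$. Therefore \emph{all four residuals are convex functions of $\sigma$}.

The discrete initial data are assumed to satisfy, as $h\to0$,
\begin{equation}\label{data}
\rho^0>0,\qquad(\rho^0,m^0)\to(\rho_0,m_0)\ \text{in }L^1,\qquad\limsup E[\rho^0,m^0]\le E[\rho_0,m_0].
\end{equation}
The cell averages of $(\rho_0+h,m_0)$ qualify by Jensen's inequality. So do the nodal values of smooth data with $\rho_0>0$.

Let $t^n=n\tau$ and $T=N\tau$, and let the step $\sigma^n$, with velocity $u^n$, lead from $(\rho^n,m^n)$ to $(\rho^{n+1},m^{n+1})$. Sums over $n$ run from $0$ to $N-1$. We set $(\rho_h,m_h,u_h)=(\rho^n,m^n,u^n)$ on $[t^n,t^{n+1})$.

\begin{theorem}\label{thm:crit}
Let $h\to0$ and $\tau/h\to0$. Suppose that \eqref{data} holds and that the steps are admissible, with
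\begin{equation}\label{crit}
\sum_n\tau\,(\A+\B_1^++\B_2^+)(\sigma^n)\to0,\qquad\sup_h\sum_n\tau\,\W(\sigma^n)<\infty .
\end{equation}
Then there is a weak solution $(\rho,u)$ such that, along a subsequence,
\begin{equation}\label{conv}
\rho_h\to\rho\ \text{in }L^\gamma(Q),\qquad m_h\overset{*}{\wto}\rho u\ \text{in }L^\infty L^a,\qquad(u_h,\nabla_hu_h)\wto(u,\nabla u)\ \text{in }L^2(Q).
\end{equation}
\end{theorem}

\noindent Appendix A contains the proof. The schemes below are designed to enforce \eqref{crit}.

\subsection{Preliminaries}

Constants $C$ and $c$ never depend on $h$, $\tau$ or $n$. We write $\omega_\eps$ for an even mollifier in $x$.

\begin{lemma}\label{lem:grid}
For $1<l<\infty$, all grid functions $f$ and all $z\in\mathbb R^d$,
\begin{gather*}
\|f-\textstyle\int f\|_s\le C\|\nabla_hf\|_2,\qquad\|f-\int f\|_l\le C\|\nabla_hf\|_l,\qquad\|f\|_\infty\le h^{-d/l}\|f\|_l,\\
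\|f(\cdot+z)-f\|_l\le C(|z|+h)\|\nabla_hf\|_l,\qquad\|D_i^\pm D_j^\pm\Delta_h^{-1}f\|_l\le C\|f\|_l ,
\end{gather*}
with any combination of signs.
\end{lemma}

These facts are standard. The Sobolev and Poincar\'e inequalities follow from the continuous ones by multilinear interpolation. The last bound follows from the discrete Marcinkiewicz multiplier theorem; see \cite{JS}. If $\rho\ge0$, $\|\rho\|_\gamma\le C$ and $\int\rho\ge c$, then integrating $u-\int u$ against $\rho$ gives
\begin{equation}\label{poinc}
\|u\|_s\le C\big(\|\nabla_hu\|_2+\|\rho u\|_1\big).
\end{equation}

Call a sequence $w_h$ \emph{$x$-compact in $L^l$} if
\[
\lim_{\eps\to0}\ \limsup_{h\to0}\ \sup_{|z|\le\eps}\|w_h(\cdot,\cdot+z)-w_h\|_{L^1L^l}=0 .
\]

\begin{lemma}[Compare {\cite[Lemma 5.1]{Lions}}]\label{lem:prod}
Let $1<l\le\infty$. Let $f_h\overset{*}{\wto}f$ in $L^\infty L^l$, with $\partial_tf_h$ bounded in $L^1(0,T;C^1(\Omega)^*)$. Let $w_h\wto w$ in $L^1(Q)$, with $w_h$ bounded in $L^2L^{l'}$ and $x$-compact in $L^{l'}$. Then $f_hw_h\to fw$ in distributions.
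\end{lemma}

\begin{proof}
For a test function $\phi$, the difference between $\iint\phi f_hw_h$ and $\iint(\omega_\eps*(\phi f_h))w_h$ vanishes as $h\to0$ and then $\eps\to0$. For fixed $\eps$, the function $\omega_\eps*(\phi f_h)$ is bounded in $L^\infty(0,T;C^1)$ and its time derivative is bounded in $L^1(0,T;C^0)$. It therefore converges in $L^2(0,T;C^0)$. Let $h\to0$, then $\eps\to0$.
\end{proof}

\begin{lemma}[See {\cite[Lemma II.1]{DL}}]\label{lem:DL}
If $z\in L^\infty(Q)$ and $u\in L^2(0,T;H^1)$, then $\dv((\omega_\eps*z)u)-\omega_\eps*\dv(zu)\to0$ in $L^1(Q)$ as $\eps\to0$.
\end{lemma}

\subsection{A Linear First-Order Step}\label{sec:low}

Put $\kappa=1+\gamma2^{|\gamma-2|}$. Given $(\rho,m)$ with $\rho>0$, find $v$ from
\begin{equation}\label{solve}
\rho v-m=\tau\big(\mu\Delta_hv+\eta\nabla_h\dv_hv-\nabla_h\Pi\big),\qquad\Pi=p(\rho)(1-\kappa\tau\dv_hv).
\end{equation}
This linear system is symmetric and positive definite. The linearized pressure $\Pi$ is of the kind used in semi-implicit methods since \cite{HA}. Next set
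\[
\theta=\frac1{1+8d\tau\|v\|_\infty/h},\qquad m^\circ=m+\theta(\rho v-m).
\]
The first-order step $\sigma_L=(u,F,G,P)$ is
\begin{equation}\label{low}
u=\theta v,\qquad F_j=u_j^+\rho-u_j^-S_j\rho,\qquad G_{ij}=u_j^+m_i^\circ-u_j^-S_jm_i^\circ,\qquad P=\theta\Pi .
\end{equation}

For a cell $x$, define the inflow weights of its neighbors $y$ by $\alpha_{x+he_j}=\tau u_j^-(x)/h$ and $\alpha_{x-he_j}=\tau u_j^+(x-he_j)/h$. Write $f_y=f(y)$ and $\delta=\tau\dv_hu$. Then \eqref{step} becomes
\begin{equation}\label{upw}
(\wt\rho,\wt m)=(\mathsf M\rho,\mathsf Mm^\circ),\qquad\mathsf Mf=(1-\delta)f+\sum_y\alpha_y(f_y-f).
\end{equation}
The choice of $\theta$ gives $2d\tau\|u\|_\infty/h=(1-\theta)/4$. This number bounds $|\delta|$, $\sum_y\alpha_y$ and the outflow $\delta+\sum_y\alpha_y$. So $\mathsf M$ has nonnegative entries, its diagonal entries are at least $3/4$, and it preserves integrals. In particular $\sigma_L$ is admissible.

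\paragraph{Stability Properties}
The numerical dissipation of this step is
\[
\N=\frac1\tau\int\Big(\sum_y\alpha_yH(\rho_y|\rho)+p(\rho)\delta^2+\theta\frac{|\rho v-m|^2}{\rho}\Big).
\]

\begin{lemma}\label{lem:low}
There are $c_1,C>0$, depending only on $\gamma$, such that for all $h$ and $\tau$
\[
\B_1(\sigma_L)\le-c_1\N,\qquad\W(\sigma_L)\le C\N,\qquad\B_2(\sigma_L)\le\frac2\tau\int\rho\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $b\in C^2(0,\infty)$ be convex. Insert \eqref{upw} into the definition of $b(\wt\rho|\rho)$ and use $\int\mathsf Mb(\rho)=\int b(\rho)$. This gives
\begin{equation}\label{l1}
\int\big(b(\wt\rho)-b(\rho)+b^\sharp(\rho)\delta\big)=\int\Big(b(\wt\rho|\rho)-\sum_y\alpha_yb(\rho_y|\rho)\Big).
\end{equation}
The value $\wt\rho$ is the convex combination of $\rho-2\rho\delta$, the midpoints $(\rho+\rho_y)/2$ and $\rho$, with weights $\frac12$, $2\alpha_y$ and $\frac12-2\sum_y\alpha_y$. Hence
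\begin{equation}\label{l2}
b(\wt\rho|\rho)\le\rho^2\delta^2\max_{[\rho/2,\,3\rho/2]}b''+\sum_y2\alpha_y\,b\big(\tfrac{\rho+\rho_y}2\big|\rho\big).
\end{equation}
By convexity, $2b(\frac{\rho+\rho_y}2|\rho)\le b(\rho_y|\rho)$. Taking $b=\lambda\log\lambda$ proves the bound on $\B_2$.

For $b=H$ this inequality can be improved. The ratio $2H(\frac{1+z}2|1)/H(z|1)$ is continuous and less than $1$ on $[0,\infty)\setminus\{1\}$. It tends to $1/2$ at $z=1$ and to $2^{1-\gamma}$ at infinity. Its supremum $\vartheta$ is therefore less than $1$. By homogeneity, \eqref{l2} yields
\begin{equation}\label{l3}
H(\wt\rho|\rho)\le(\kappa-1)p(\rho)\delta^2+\vartheta\sum_y\alpha_yH(\rho_y|\rho).
\end{equation}
Likewise $H(1|z)/H(z|1)$ has finite limits at $0$, $1$ and $\infty$, so $H(\rho|\rho_y)\le CH(\rho_y|\rho)$. For the upwind flux, $g_j=|u_j||S_j\rho-\rho|$. The second term of $\W$ thus equals
\[
\frac1\tau\int\sum_y\alpha_y\big(H(\rho_y|\rho)+H(\rho|\rho_y)\big).
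\]
Together with \eqref{l3}, this proves $\W\le C\N$.

The function $|m|^2/\rho$ is convex and homogeneous of degree one. So \eqref{upw} implies $\int|\wt m|^2/\wt\rho\le\int|m^\circ|^2/\rho$. Moreover
\[
\frac{|m^\circ|^2-|m|^2}{2\rho}=\theta(\rho v-m)\cdot v-\theta\Big(1-\frac\theta2\Big)\frac{|\rho v-m|^2}\rho .
\]
Testing \eqref{solve} with $\theta v$ and using $\theta\le1$, we find
\begin{equation}\label{l4}
\int\frac{|m^\circ|^2-|m|^2}{2\rho}+\frac\theta2\int\frac{|\rho v-m|^2}\rho+\tau\D(u)\le\int p(\rho)(\delta-\kappa\delta^2).
\end{equation}
Add \eqref{l1} with $b=H$ and apply \eqref{l3}. The terms $p(\rho)\delta$ cancel, and the bound on $\B_1$ follows with $c_1=\min\{\frac12,1-\vartheta\}$.
\end{proof}

\paragraph{Consistency}
For convergence we require
\begin{equation}\label{cfl}
\tau\,h^{-1-d/s}\to0 .
\end{equation}
For $d=3$ this means $\tau=o(h^{3/2})$. For $d=2$ it allows $\tau=h^{1+\eps}$ for any $\eps>0$, since $s$ may be taken large.

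\begin{lemma}\label{lem:cons}
Let $h\to0$ with \eqref{cfl}, and fix $C_0>0$. There are numbers $\eps_h\to0$ such that, for all states with $E[\rho,m]\le C_0$ and $\int\rho\ge1/C_0$,
\[
(\A+\B_2^+)(\sigma_L)\le\eps_hZ,\qquad Z=1+\D(u)+\N .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:low} and H\"older's inequality,
\[
\B_2\le2\N^{1/\gamma}\big(\tau\|\dv_hu\|_2^2\big)^{1-1/\gamma}\le C\tau^{1-1/\gamma}Z .
\]
By \eqref{l4} and $|\delta|\le1/4$, the integral $\int|m^\circ|^2/\rho$ is bounded. Hence $m$, $m^\circ$ and $\rho u=m^\circ-(1-\theta)m$ are bounded in $L^a$, and \eqref{poinc} gives $\|u\|_s\le CZ^{1/2}$. We also have
\begin{equation}\label{c1}
\frac{g_j}{1+\rho+S_j\rho}\le|u_j|,\qquad\|G-m\otimes u\|_r\le C\|u\|_s,\qquad|P-p(\rho)|\le C(1-\theta)p(\rho).
\end{equation}
Thus $\A\le CZ^{1/2}$. It remains to show that $\A\to0$ along any sequence of states for which $h\to0$ and $Z$ stays bounded.

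Along such a sequence $1-\theta\le C\tau h^{-1-d/s}\|u\|_s\to0$, so $\|P-p(\rho)\|_1\to0$. Next, $\theta\|\rho v-m\|_1^2\le\tau\N\int\rho\to0$. Hence $m^\circ-m$ and $\rho u-m$ tend to zero in $L^1$. Also $\|S_ju-u\|_2\le Ch$.

We claim that $g_j\to0$ in measure. Outside a set of measure $O(1/K)$, the values $\rho$, $S_j\rho$ and $|u_j|$ are at most $K$. There $g_j\ge\eps$ implies $|S_j\rho-\rho|\ge\eps/K$, and so $|H'(S_j\rho)-H'(\rho)|\ge c(\eps,K)>0$. The claim follows because $\int g_j|H'(S_j\rho)-H'(\rho)|\le h\W\to0$.

Now $G_{ij}=m_i^\circ u_j-u_j^-(S_jm_i^\circ-m_i^\circ)$. Up to terms that vanish in measure,
\[
G_{ij}-m_iu_j=-u_j^-(S_j\rho-\rho)u_i-u_j^-(S_j\rho)(S_ju_i-u_i),
\]
and the right side also vanishes in measure. Since $a'<s$ and $q<r$, the bounds \eqref{c1} turn convergence in measure into convergence in the norms that define $\A$.
\end{proof}

\subsection{High-Order Schemes}\label{sec:high}

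Choose any rule that proposes a step $\sigma_H^n$ from $(\rho^n,m^n)$. By \eqref{embed}, any conservative method will do. We assume nothing about its stability or accuracy. Set $R^0=1/|\log h|$, and define the cost of an admissible proposal by
\[
\mathcal C^n=\big(\A+\B_1^++\B_2^++R^0\W\big)(\sigma_H^n).
\]
Let $\sigma_L^n$ be the step \eqref{low} from the same state. The scheme is
\begin{subequations}\label{scheme}
\begin{gather}
\frac{R^{n+1}-R^n}\tau=-\xi^{n+1}\mathcal C^n,\qquad\xi^{n+1}=\min\Big\{1,\frac{2R^{n+1}}{R^n}\Big\},\label{schemeR}\\
\sigma^n=\xi^{n+1}\sigma_H^n+(1-\xi^{n+1})\sigma_L^n ,
\end{gather}
\end{subequations}
and $(\rho^{n+1},m^{n+1})$ is the result of $\sigma^n$. If the proposal is undefined or not admissible, we set $\xi^{n+1}=0$ and read every term with this factor as zero.

As in \cite{QYWD}, the rate in \eqref{schemeR} is explicit and the factor is implicit. The unique solution is
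\begin{equation}\label{xi}
\xi^{n+1}=\min\Big\{1,\frac{2R^n}{R^n+2\tau\mathcal C^n}\Big\}.
\end{equation}
So one computes the proposal, its cost and $\xi^{n+1}$ in turn. The system \eqref{solve} has to be solved only if $\xi^{n+1}<1$.

\paragraph{Stability Properties}

\begin{lemma}\label{lem:R}
We have $0\le\xi^{n+1}\le1$, $0<R^{n+1}\le R^n$ and $\sum_n\tau\xi^{n+1}\mathcal C^n\le R^0$. Suppose that the proposed method, run by itself, makes admissible steps with $\sum_n\tau\mathcal C^n\le R^0/2$. Then $\xi^{n+1}=1$ for all $n<N$, so that \eqref{scheme} reproduces that method.
\end{lemma}

\begin{proof}
For an admissible proposal, \eqref{xi} gives $\xi^{n+1}>0$, and $R^{n+1}\ge\xi^{n+1}R^n/2>0$. Otherwise $R^{n+1}=R^n$. Summing \eqref{schemeR} bounds the total cost. Under the last hypothesis, induction gives $R^n\ge R^0/2+\tau\mathcal C^n\ge2\tau\mathcal C^n$, and hence $\xi^{n+1}=1$.
\end{proof}

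\begin{theorem}\label{thm:stab}
Let $\rho^0>0$. For all $h$ and $\tau$ the scheme \eqref{scheme} is well defined, keeps $\rho^n>0$, and conserves mass and momentum. With $E^n=E[\rho^n,m^n]$,
\[
E^{n+1}+R^{n+1}+\tau\xi^{n+1}\D(u_H^n)+\tau(1-\xi^{n+1})\big(\D(u_L^n)+c_1\N^n\big)\le E^n+R^n .
\]
In particular $E^n\le E^0+R^0$ for all $n$.
\end{theorem}

\begin{proof}
A convex combination of admissible steps is admissible, and \eqref{step} is conservative. Convexity of $E$ gives
\[
E^{n+1}-E^n\le\tau\xi^{n+1}\big(\B_1(\sigma_H^n)-\D(u_H^n)\big)+\tau(1-\xi^{n+1})\big(\B_1(\sigma_L^n)-\D(u_L^n)\big).
\]
Now use $\tau\xi^{n+1}\B_1(\sigma_H^n)\le R^n-R^{n+1}$ and Lemma \ref{lem:low}.
\end{proof}

\paragraph{Convergence to Weak Solutions}

\begin{theorem}\label{thm:conv}
Let $d\in\{2,3\}$ and $\gamma>d/2$. Let $h\to0$ with \eqref{data} and \eqref{cfl}. For any choice of proposals, a subsequence of the solutions of \eqref{scheme} converges to a weak solution of \eqref{NS} in the sense \eqref{conv}.
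\end{theorem}

\begin{proof}
By Theorem \ref{thm:stab}, Lemma \ref{lem:cons} applies at every step with the same $C_0$, and $\sum_n\tau(1-\xi^{n+1})Z^n\le C$. Convexity of the residuals and Lemmas \ref{lem:low}--\ref{lem:R} give
\[
\sum_n\tau(\A+\B_1^++\B_2^+)(\sigma^n)\le R^0+C\eps_h\to0,\qquad\sum_n\tau\W(\sigma^n)\le1+C .
\]
Since \eqref{cfl} implies $\tau/h\to0$, Theorem \ref{thm:crit} applies.
\end{proof}

\begin{remark}
The residual $\A$ measures fluxes, and not their divergences. An accepted proposal therefore need not be a small source term added to the upwind scheme. This is why Theorem \ref{thm:crit} is proved for general steps.
\end{remark}

\section{Examples of Arbitrary Order}\label{sec:order}

\subsection{Central Runge--Kutta Proposals}

Fix $k\ge2$, and let $\mathsf D_j$ be the central difference of order $2k$. It is skew-adjoint. It factors as $\mathsf D_j=D_j^-\mathsf I_j$, where $\mathsf I_j$ is a fixed finite combination of shifts whose coefficients sum to one. Let $U=(\rho,m)$, and let $f_j(U)=(m_j,\,m_jm/\rho+p(\rho)e_j)$ be the Euler fluxes. Replacing derivatives in \eqref{NS} by differences gives
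\begin{equation}\label{ode}
\dot U=\mathcal F_h(U)=-\sum_j\mathsf D_jf_j(U)+\big(0,\mathsf A(m/\rho)\big),\qquad\mathsf Aw=\mu\sum_j\mathsf D_j^2w+\eta\,\mathsf D(\mathsf D\cdot w).
\end{equation}
The proposal is one step for \eqref{ode} of an explicit Runge--Kutta method of order $k$. Such methods exist for every $k$ \cite{HNW}. The proposal is undefined if a stage density fails to be positive. Its fluxes $(F_j,\Sigma_{\cdot j})$ are obtained by applying $\mathsf I_j$ to the weighted sum of the stage fluxes, and $\sigma_H$ is given by \eqref{embed}.

\subsection{Error Estimate}

\begin{theorem}\label{thm:err}
Let $V=(\rho,\rho u)\in C^\infty([0,T]\times\Omega)$ solve \eqref{NS} with $\rho>0$. Let $V^n$ denote its nodal values at $t^n$. Start \eqref{scheme}, with the above proposals, from $V^0$. There are $c_0,h_0,C>0$ such that, if $h\le h_0$ and $\tau\le c_0h^2$, then $\xi^{n+1}=1$ for all $n<N$ and
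\[
\max_{n\le N}\|(\rho^n,m^n)-V^n\|_2\le C(\tau^k+h^{2k}).
\]
\end{theorem}

\begin{proof}
We first analyze the Runge--Kutta iteration $U^{n+1}=\mathcal S_h(U^n)$ by itself, by linearization in the manner of Strang \cite{Strang}. We then estimate its cost. Assume $\tau\le h^2$ throughout.

\emph{Local error.} Let $\mathcal S$ be the same Runge--Kutta map with derivatives in place of the $\mathsf D_j$. The method is explicit, so $\mathcal S(V(t))$ is a smooth function of $(\tau,t,x)$ for small $\tau$. Its Taylor coefficients in $\tau$, and those of $V(t+\tau)$, are the usual sums of elementary differentials. They agree through order $k$ by the order conditions. On smooth functions,
\[
\|\mathsf D_jf\|_{C^l}\le C\|f\|_{C^{l+1}},\qquad\|\mathsf D_jf-\partial_jf\|_{C^l}\le Ch^{2k}\|f\|_{C^{l+2k+1}} .
\]
By induction over the stages, the stages and results of $\mathcal S_h$ and $\mathcal S$ started from $V(t)$ differ by $O(\tau h^{2k})$ in every $C^l$. So the stages $V_i$ of $\mathcal S_h(V^n)$ equal $V^n+O(\tau)$, and
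\begin{equation}\label{loc}
\|\mathcal S_h(V^n)-V^{n+1}\|_\infty\le C\tau(\tau^k+h^{2k}).
\end{equation}

\emph{Linearization.} Put $e=U^n-V^n$ and $J=\mathcal F_h'(V^n)$, and assume inductively that $\|e\|_\infty\le h^2$. For $U$ uniformly close to $V^n$ we have, in the operator norms of both $L^2$ and $L^\infty$,
\[
\|\mathcal F_h'(U)\|\le Ch^{-2},\qquad\|\mathcal F_h'(U)-J\|\le Ch^{-2}\|U-V^n\|_\infty .
\]
Hence the stages $U_i$ of $\mathcal S_h(U^n)$ satisfy $\|U_i-V^n\|_\infty\le Ch^2$ and $\|U_i-V_i\|_2\le C\|e\|_2$. Moreover $\mathcal F_h(U_i)-\mathcal F_h(V_i)=J(U_i-V_i)+O(\|e\|_2)$ in $L^2$. With the stability polynomial $\mathsf P(z)=1+z+z^2\mathsf Q(z)$, this yields
\begin{equation}\label{lin}
\|\mathcal S_h(U^n)-\mathcal S_h(V^n)-\mathsf P(\tau J)e\|_2\le C\tau\|e\|_2 .
\end{equation}

\emph{Linear stability.} Let $\mathsf H$ be the Hessian of $|m|^2/(2\rho)+H(\rho)$ at $V^n$. It is uniformly positive definite. The matrices $\mathsf Hf_j'(V^n)$ are symmetric, because the energy is an entropy for the Euler system \cite{FrL}. Put $(e,e^*)_n=\int e\cdot\mathsf He^*$, with norm $|\cdot|_n$. The momentum component of $\mathsf He$ is the linearized velocity $w=(e_m-ue_\rho)/\rho$, and
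\[
Je=-\sum_j\mathsf D_j\big(f_j'(V^n)e\big)+(0,\mathsf Aw).
\]
The commutator of $\mathsf D_j$ with a Lipschitz multiplier is bounded on $L^2$ uniformly in $h$. Symmetry and skew-adjointness therefore give
\[
(Je,e)_n\le-\mu\|\mathsf Dw\|_2^2+C\|e\|_2^2 .
\]
With $Y=\|\mathsf Dw\|_2+\|e\|_2$, we also have $\|Je\|_2\le Ch^{-1}Y$, and $|(Je^*,e)_n|\le Ch^{-1}\|e^*\|_2Y$ for every $e^*$. Since $\tau J$ is bounded,
\[
|\mathsf P(\tau J)e|_n^2\le|e|_n^2+2\tau(Je,e)_n+C\tau^2h^{-2}Y^2\le(1+C\tau)|e|_n^2
\]
when $c_0$ is small enough. Also $|\cdot|_{n+1}\le(1+C\tau)|\cdot|_n$. By \eqref{loc}, \eqref{lin} and Gronwall's lemma,
\[
\|U^{n+1}-V^{n+1}\|_2\le C(\tau^k+h^{2k})\le Ch^4 .
\]
The maximum norm of the error is then at most $Ch^{4-d/2}\le h^2$ for small $h$. This closes the induction.

\emph{Cost.} All stages equal $V^n+O(h^2)$ uniformly, so the steps are admissible. For the same reason $F$, $\Sigma$ and the first differences of smooth functions of $U^n$ agree with their exact counterparts up to $O(h)$. It follows that $U^{n+1}-U^n=O(\tau)$ and $g_j=O(h)$. Hence $\A$ and $\W$ are $O(h)$. For a smooth function $\phi$ of the state, Taylor expansion and summation by parts give
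\[
\int\frac{\phi(U^{n+1})-\phi(U^n)}\tau=\int\nabla_h\phi'(U^n):(F,\Sigma)+O(\tau)=\frac d{dt}\int\phi(V)\Big|_{t^n}+O(h).
\]
Take for $\phi$ the energy density, and then $\rho\log\rho$. The exact balance laws show that $\B_1$ and $\B_2$ are $O(h)$. Thus $\sum_n\tau\mathcal C^n\le Ch\le R^0/2$ for small $h$. By Lemma \ref{lem:R}, $\xi^{n+1}=1$ and $(\rho^n,m^n)=U^n$.
\end{proof}

\begin{remark}
Any choice $\tau=o(h^2)$ meets the step conditions of both Theorem \ref{thm:conv} and Theorem \ref{thm:err} for small $h$. No parameter of the scheme then depends on the solution or on its regularity.
\end{remark}

\section{Concluding Remarks}\label{sec:end}

High order is compatible with convergence to finite-energy weak solutions of the compressible Navier--Stokes equations, and no nonlinear solver is needed. The compactness argument uses a discretization only through four convex scalar quantities, and one positive auxiliary variable can control all of them.

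The results are limited to uniform periodic grids and $\gamma>d/2$, so they do not reach the smaller exponents of \cite{HPZ,LZ}. Convergence holds along subsequences, as in \cite{Karper}. High order is proved only for smooth flows without vacuum. The weight $\xi^{n+1}$ is global, so an unresolved region can reduce the accuracy elsewhere. We report no computations.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix A. Proof of Theorem \ref{thm:crit}}

The components of $\sigma^n$ are extended as constants on $[t^n,t^{n+1})$. We write $p_h=p(\rho_h)$ and $b_h=b(\rho_h)$. The functions $\wh\rho_h$, $\wh m_h$ and $\wh b_h$ are the piecewise linear interpolants in time of $\rho^n$, $m^n$ and $b(\rho^n)$. We pass to subsequences without comment. For $K>0$ let $\Psi_K(z)=\max\{-K,\min\{z,K\}\}$.

\paragraph{Step 1. Bounds and weak limits.}
By \eqref{crit}, uniformly in $n$,
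\begin{equation}\label{A0}
E[\rho^n,m^n]+\sum_{l<n}\tau\D(u^l)\le E[\rho^0,m^0]+o(1).
\end{equation}
So $\rho_h$ and $\wh\rho_h$ are bounded in $L^\infty L^\gamma\subset L^\infty L^a$, the momenta $m_h$ and $\wh m_h$ are bounded in $L^\infty L^a$, and $\nabla_hu_h$ is bounded in $L^2(Q)$. Mass is conserved and $\|\rho_hu_h\|_1\le C+\A^{1/2}$. Hence \eqref{poinc} bounds $u_h$ in $L^2L^s$. By Lemma \ref{lem:grid} and interpolation, $u_h$ is $x$-compact in $L^l$ for every $l<s$. The product of $u_h$ with any sequence bounded in $L^\infty L^a$ is bounded in $L^2L^r\subset L^r(Q)$.

H\"older's inequality gives $\|g_j\|_1\le C\A$. Thus $F_h$, $G_h$ and $P_h$ are bounded in $L^1(Q)$. Since $\tau/h\to0$, \eqref{step} shows that $\wh\rho_h-\rho_h$ and $\wh m_h-m_h$ tend to zero in $L^1(Q)$. So does $\wh b_h-b_h$ when $b$ is Lipschitz. The products of the first two differences with $u_h$ vanish in measure, and therefore in $L^q(Q)$. Consequently
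\begin{equation}\label{A1}
F_h-\wh\rho_hu_h,\quad\wh m_h-\wh\rho_hu_h,\quad P_h-p_h\ \to0\ \text{ in }L^1(Q),\qquad G_h-\wh m_h\otimes u_h\to0\ \text{ in }L^1L^q .
\end{equation}

Let $\rho$, $m$, $u$ be the weak limits. Then $\nabla_hu_h\wto\nabla u$. Lemma \ref{lem:prod} with $l=a$ gives $\wh\rho_hu_h\wto\rho u$ and $\wh m_h\otimes u_h\wto m\otimes u$. Hence $m=\rho u$, and every term of \eqref{step} except the pressure converges to its counterpart in \eqref{NS}, with the correct initial data. Inequality \eqref{en} follows from \eqref{A0}, after integration against a nonnegative function of $t$, by weak lower semicontinuity of convex functionals. It remains to prove \eqref{ren} and $\rho_h\to\rho$ in $L^\gamma(Q)$.

\paragraph{Step 2. The discrete renormalized equation.}
Let $b\in C^2(0,\infty)$ satisfy $\Lambda_b:=\sup|b''|/H''<\infty$. For a single step put
\[
\Gamma_j(x,\lambda)=b(\lambda)u_j(x)+b'(\lambda)\big(F_j(x)-\lambda u_j(x)\big).
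\]
Multiplying the mass equation by $b'(\rho)$ gives
\[
\frac{b(\wt\rho)-b(\rho)}\tau+\sum_j\frac{\Gamma_j(x,\rho(x))-\Gamma_j(x-he_j,\rho(x))}h+b^\sharp(\rho)\dv_hu=\frac{b(\wt\rho|\rho)}\tau .
\]
We have $|b(\wt\rho|\rho)|\le\Lambda_bH(\wt\rho|\rho)$. For $\lambda$ between $\rho$ and $S_j\rho$,
\[
|\partial_\lambda\Gamma_j|=|b''(\lambda)||F_j-\lambda u_j|\le\Lambda_bH''(\lambda)g_j .
\]
On each face, replace the argument $\lambda$ by the larger of the two adjacent densities, $\rho_j^*=\max\{\rho,S_j\rho\}$. This changes the equation in at most one of the two cells, by at most $\Lambda_bg_j|D_j^+H'(\rho)|$. With $B_j=S_j^{-1}\Gamma_j(\cdot,\rho_j^*)$ we obtain
\begin{equation}\label{A2}
\partial_t\wh b_h+\sum_jD_j^+B_j+b^\sharp(\rho_h)\dv_hu_h=\M_b,\qquad\|\M_b\|_{L^1(Q)}\le\Lambda_b\sum_n\tau\W(\sigma^n)\le C\Lambda_b .
\end{equation}

Call $b$ a \emph{cutoff} if in addition $b\in C^2[0,\infty)$ and $b$ is constant on some interval $[K,\infty)$. A cutoff satisfies
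\[
|b'(z)|\le\frac{C_b}{1+z},\qquad|b(z)-b(\lambda)|\le C_b\frac{z-\lambda}{1+z}\qquad(0\le\lambda\le z),
\]
as one sees by treating $z\le2K$ and $z>2K$ separately. Since $|u_j||S_j\rho-\rho|\le g_j$, it follows that
\[
|\Gamma_j(\cdot,\rho_j^*)-b(S_j\rho)u_j|\le C_b\frac{g_j}{1+\rho+S_j\rho}.
\]
Also $S_j^{-1}u_h-u_h\to0$ in $L^1L^{a'}$. For every cutoff we therefore have
\begin{equation}\label{A3}
B-b_hu_h\to0\quad\text{in }L^1L^{a'} .
\end{equation}
By \eqref{A2} and \eqref{A3}, Lemma \ref{lem:prod} applies to $f_h=\wh b_h$. In particular $b_hu_h\wto\ov b\,u$ in $L^2L^{a'}$, where $\ov b$ is the weak-$*$ limit of $b_h$.

\paragraph{Step 3. The potential of the momentum.}
Put $\K_{ij}=D_i^-D_j^-\Delta_h^{-1}$ and $\Phi_h=\Delta_h^{-1}\dv_h\wh m_h$. Then $D_j^-\Phi_h=\sum_i\K_{ij}\wh m_{h,i}$. By Lemma \ref{lem:grid}, $\Phi_h$ and $D_j^-\Phi_h$ are bounded in $L^\infty L^a$. Let $\mathcal L_h=\partial_t+\sum_ju_{h,j}D_j^-$. Apply $\Delta_h^{-1}\dv_h$ to the momentum equation, and use \eqref{A1} and the boundedness of $\K_{ij}$ on $L^q$. This gives
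\begin{equation}\label{A4}
p_h-\nu\dv_hu_h+\mathcal L_h\Phi_h=X_h+o(1)\quad\text{in }L^1(Q),
\end{equation}
where
\[
X_h=\int p_h+\sum_{i,j}\big(u_{h,j}\K_{ij}\wh m_{h,i}-\K_{ij}(u_{h,j}\wh m_{h,i})\big).
\]

The sequence $X_h$ is bounded in $L^2L^r$. We show that it is $x$-compact in $L^1$. For grid functions $w$ and $f$ set $\psi=D_i^-\Delta_h^{-1}f$ and $\zeta=\Delta_h(w\psi)-D_i^-(wf)$. The terms $w\Delta_h\psi$ and $wD_i^-f$ in $\zeta$ cancel. So the product rule and Lemma \ref{lem:grid} give
\[
\|\zeta\|_a\le C[w]\|f\|_a,\qquad[w]=\|\nabla_hw\|_\infty+\|\nabla_h^2w\|_\infty .
\]
Applying $D_j^-\Delta_h^{-1}$ to $\zeta$ yields
\[
w\K_{ij}f-\K_{ij}(wf)=D_j^-\Delta_h^{-1}\zeta-(D_j^-w)S_j^{-1}\psi .
\]
The discrete gradient of the right side is bounded in $L^a$ by $C[w]\|f\|_a$.

Let $u_h^\eps$ consist of the nodal values of $\omega_\eps*u_h$, so that $[u_h^\eps]\le C_\eps\|u_h\|_2$. With $u_h^\eps$ in place of $u_h$, the sequence $X_h$ is thus $x$-compact. The replacement changes $X_h$ in $L^1L^q$ by at most $C\|u_h-u_h^\eps\|_{L^1L^l}$, where $1/l=1/q-1/a$. Since $l<s$, this vanishes as $h\to0$ and then $\eps\to0$. Hence $X_h$ is $x$-compact. If $X$ is its weak limit, Lemma \ref{lem:prod} with $l=\infty$ gives, for every cutoff,
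\begin{equation}\label{A5}
b_hX_h\wto\ov b\,X .
\end{equation}

\paragraph{Step 4. The pressure is equi-integrable.}
By \eqref{A4}, $p_h+\partial_t\Phi_h=Y_h+o(1)$ in $L^1(Q)$, with $Y_h$ bounded in $L^r(Q)$. Fix a smooth $\chi$ with values in $[0,1]$ that is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. For $k\ge1$ take $b(\lambda)=\chi(\lambda/k)$. Then $\Lambda_b\le Ck^{-\gamma}$. The functions $b(\rho^n)$ and $b^\sharp(\rho^n)$ are bounded uniformly in $k$ and are supported on a set of measure at most $Ck^{-\gamma}$.

Let $w=\wh b_h$ where $|\Phi_h|\le K$, and $w=1$ elsewhere. Then $\wh b_h\le w\le1$ and $\iint w\le C(k^{-\gamma}+K^{-a})$. On each time step $p_h$ is constant in time and the time average of $\wh b_h$ is at least $b_h/2$. Hence
\[
\frac12\iint_{\{\rho_h>k\}}p_h\le\iint p_hw=\iint Y_hw-\iint\partial_t\big(\Phi_h-\Psi_K(\Phi_h)\big)-\iint\wh b_h\,\partial_t\Psi_K(\Phi_h)+o(1).
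\]
The first term on the right is at most $C(k^{-\gamma}+K^{-a})^{1/r'}$. The second is at most $2\sup_t\int_{\{|\Phi_h|>K\}}|\Phi_h|\le CK^{1-a}$. By \eqref{A2}, the third equals
\[
-\Big[\int\wh b_h\Psi_K(\Phi_h)\Big]_0^T+\iint\sum_jB_jD_j^-\Psi_K(\Phi_h)+\iint\Psi_K(\Phi_h)\big(\M_b-b^\sharp(\rho_h)\dv_hu_h\big).
\]
Using \eqref{A3} and $|D_j^-\Psi_K(\Phi_h)|\le|D_j^-\Phi_h|$, we bound this by $Ck^{-\gamma/r'}+CKk^{-\gamma/2}+o(1)$. The choice $K=k^{\gamma/4}$ gives
\[
\lim_{k\to\infty}\limsup_{h\to0}\iint_{\{\rho_h>k\}}p_h=0 .
\]
So $p_h$ is equi-integrable, and then so is $\partial_t\Phi_h$.

\paragraph{Step 5. The effective viscous flux.}
The bounds on $\partial_t\Phi_h$ and $D_j^-\Phi_h$ imply $\Phi_h\to\Phi$ in $L^1(Q)$, where $\partial_t\Phi\in L^1(Q)$ and $\nabla\Phi\in L^\infty L^a$. Difference quotients make sense for all functions on $Q$, and $D_j^-\Phi\to\partial_j\Phi$ in $L^2L^a$. Put $\varphi_h=\Phi_h-\Phi$. Fix a cutoff $b$, a function $\phi\in C_c^\infty(Q)$ and $\eps>0$.

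The function $\mathcal L_h(\varphi_h-\Psi_\eps(\varphi_h))$ is dominated by $|\partial_t\varphi_h|+\sum_j|u_{h,j}||D_j^-\varphi_h|$, which is equi-integrable. It vanishes almost everywhere outside the set where $|\varphi_h|$ or some $|S_j^{-1}\varphi_h|$ exceeds $\eps$. The measure of that set tends to zero, so the function tends to zero in $L^1(Q)$. Using also \eqref{A3} and $\wh b_h-b_h\to0$ in measure, we get
\begin{align*}
\iint\phi\,b_h\mathcal L_h\varphi_h&=\iint\phi\Big(\wh b_h\partial_t\Psi_\eps(\varphi_h)+\sum_jB_jD_j^-\Psi_\eps(\varphi_h)\Big)+o(1)\\
&=-\iint\Psi_\eps(\varphi_h)\Big(\partial_t(\phi\wh b_h)+\sum_jD_j^+(\phi B_j)\Big)+o(1).
\end{align*}
By \eqref{A2} the last bracket is bounded in $L^1(Q)$. The right side is therefore at most $C\eps+o(1)$ in absolute value. Since $\eps$ is arbitrary, $b_h\mathcal L_h\varphi_h\to0$ in distributions. Together with $b_hu_h\wto\ov bu$, this shows
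\[
b_h\mathcal L_h\Phi_h\to\ov b\,(\partial_t\Phi+u\cdot\nabla\Phi)\quad\text{in distributions}.
\]

Let $(\rho_h,\dv_hu_h)$ generate a Young measure in the variables $(\lambda,\varsigma)$. From now on a bar denotes integration against it, and $\Cov$ denotes the corresponding covariance. Weak limits of equi-integrable continuous functions of $(\rho_h,\dv_hu_h)$ are given by these integrals. In particular $\ov\lambda=\rho$ and $\ov\varsigma=\dv u$. Moreover $\Theta=(\ov{\varsigma^2})^{1/2}\in L^2(Q)$.

Multiply \eqref{A4} by $b_h$ and pass to the limit, using \eqref{A5}. Subtract $\ov b$ times the same limit for the cutoff $1$. The result is
\begin{equation}\label{A6}
\Cov(p,b)=\nu\Cov(\varsigma,b)\quad\text{a.e. in }Q .
\end{equation}

\paragraph{Step 6. The limit is renormalized.}
This step and the next follow Feireisl's argument \cite{Feireisl,FNP}, with the additional term $\M_b$. Let $T_1$ be smooth, concave and nondecreasing, with $T_1(\lambda)=\lambda$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. For integers $k\ge1$, the function $T_k(\lambda)=kT_1(\lambda/k)$ is a $1$-Lipschitz cutoff with $\Lambda_{T_k}\le Ck^{1-\gamma}$. It satisfies
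\[
\big(p(\lambda)-p(\lambda_*)\big)\big(T_k(\lambda)-T_k(\lambda_*)\big)\ge|T_k(\lambda)-T_k(\lambda_*)|^{\gamma+1}.
\]
Integrate in both variables and put $\mathcal V_k=\Cov(T_k,T_k)$. Jensen's inequality and \eqref{A6} give
\[
\mathcal V_k^{(\gamma+1)/2}\le\Cov(p,T_k)=\nu\Cov(\varsigma,T_k)\le\nu\Theta\,\mathcal V_k^{1/2}.
\]
With Fatou's lemma we conclude that, almost everywhere,
\begin{equation}\label{A7}
\Cov(\varsigma,T_k)\ge0,\qquad\mathcal V_k\le\mathcal V:=\ov{(\lambda-\rho)^2}\le(\nu\Theta)^{2/\gamma}.
\end{equation}
In particular $\mathcal V\in L^1(Q)$, and $\ov{\lambda^2}<\infty$ almost everywhere.

To include the initial data, extend $\rho_h$ by $\rho^0$, and $u_h$ and $F_h$ by zero, to $-1<t<0$. The limit of \eqref{A2} shows that $z=\ov{T_k}$ satisfies
\[
\partial_tz+\dv(zu)+\ov{T_k^\sharp\varsigma}=\M^k\quad\text{on }(-1,T)\times\Omega,
\]
where $\M^k$ is a measure of total variation at most $Ck^{1-\gamma}$.

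Let $\beta\in C^1[0,\infty)$ be constant on $[K,\infty)$. If a function $y(t)$ satisfies $y'=f+\M$ with $f$ integrable and $\M$ a measure, then $(\beta(y))'-\beta'(y)f$ has total variation at most $\|\beta'\|_\infty$ times that of $\M$. This follows by mollifying in $t$. Apply it to $\omega_\eps*z$ for almost every $x$, and let $\eps\to0$ using Lemma \ref{lem:DL}. We find that
\begin{equation}\label{A8}
\partial_t\beta(z)+\dv(\beta(z)u)+\beta^\sharp(z)\dv u+\beta'(z)\,\ov{T_k^\sharp\varsigma}
\end{equation}
is a measure of total variation at most $C\|\beta'\|_\infty k^{1-\gamma}$.

Now let $k\to\infty$, so that $z\to\rho$ almost everywhere. Since $|T_k^\sharp|\le T_k\mathbf 1_{\{\lambda>k\}}$, the last term of \eqref{A8} is bounded by
\[
C\,\mathbf 1_{\{z\le K\}}\,\Theta\,\Big(\ov{T_k^2\mathbf 1_{\{\lambda>k\}}}\Big)^{1/2}.
\]
This tends to zero wherever $\ov{\lambda^2}<\infty$. Because $\ov{T_k^2}=z^2+\mathcal V_k$, it is dominated by $C\Theta(K^2+\mathcal V)^{1/2}\in L^1(Q)$. Dominated convergence proves \eqref{ren}.

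\paragraph{Step 7. Strong convergence of the density.}
Let $L_k(\lambda)=\lambda\int_1^\lambda T_k(y)y^{-2}\,dy$. This function is convex and satisfies $L_k^\sharp=T_k$. It equals $\lambda\log\lambda$ on $[0,k]$ and is affine on $[3k,\infty)$, with some slope $c_k$.

The function $b=\lambda\log\lambda-L_k$ has $b''=(1-T_k')/\lambda$, so $\Lambda_b\le k^{1-\gamma}$. Integrate \eqref{A2} for this $b$ over $\Omega$ and subtract the result from $\B_2$. Sum in time and let $h\to0$. By \eqref{crit}, for almost every $t$,
\[
\int\ov{L_k}(t)+\int_0^t\!\!\int\ov{T_k\varsigma}\le\int L_k(\rho_0)+Ck^{1-\gamma}.
\]
Next apply \eqref{ren} to $\beta(\lambda)=L_k(\lambda+\eps)-c_k\lambda$. As $\eps\to0$, we have $\beta\to L_k-c_k\lambda$ and $\beta^\sharp\to T_k$ uniformly. With conservation of mass this gives
\[
\int L_k(\rho(t))+\int_0^t\!\!\int T_k(\rho)\dv u=\int L_k(\rho_0).
\]
Subtract the two relations and use $\Cov(\varsigma,T_k)\ge0$:
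\[
\int\big(\ov{L_k}-L_k(\rho)\big)(t)\le\iint\big|T_k(\rho)-\ov{T_k}\big|\,|\dv u|+Ck^{1-\gamma}.
\]
The difference $T_k(\rho)-\ov{T_k}$ tends to zero almost everywhere and is dominated by $\mathcal V^{1/2}\in L^2(Q)$. So the right side vanishes as $k\to\infty$. The integrand on the left is nonnegative and tends to $\ov{\lambda\log\lambda}-\rho\log\rho$. By Fatou's lemma this limit is zero almost everywhere.

Since $\lambda\log\lambda$ is strictly convex, the Young measure of $\rho_h$ is the Dirac mass at $\rho$. Thus $\rho_h\to\rho$ in measure. By Step 4 the convergence holds in $L^\gamma(Q)$. Hence $P_h\to p(\rho)$ in $L^1(Q)$, and $(\rho,u)$ is a weak solution. \qed

\end{document}
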